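# Identification and Polynomial-Time Estimation of Mixed Linear Regressions with an Unknown Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate a mixture of $k$ linear regressions in $d$ dimensions in polynomial time when the distribution of the covariates is unknown. Earlier algorithms need time exponential in $k$ unless the covariates are Gaussian or the coefficient vectors are linearly independent. We assume instead that the covariates are centered and sub-Gaussian, and that their law dominates a multiple of some Gaussian-smoothed sub-Gaussian law. We first show that this positivity condition lets short exponential sums be extrapolated away from the design, at a cost free of dimension and frequency. We then estimate the characteristic function of the coefficients by a sequence of debiased ridge regressions. This recovers the coefficients in time polynomial in $d$, $k$, and the inverses of the accuracy, the separation and the smallest weight. With Gaussian noise, it also estimates conditional densities without any separation. Finally, we show that dropping positivity makes the problem as hard as learning sparse parities with noise.

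***Keywords*** mixed linear regression • random coefficients • debiased machine learning

## 1 Introduction

A single regression is often a poor description of a population. In a *mixture of linear regressions*, each unit follows one of $k$ linear models, and the analyst does not see which (De Veaux, 1989). For example, consumers may fall into segments that respond differently to prices, with one purchase recorded per consumer. The analyst rarely controls the distribution of the covariates, called the *design*, and it may be skewed or clustered. The problem is to recover the $k$ coefficient vectors efficiently when both $k$ and the dimension $d$ are large.

Earlier algorithms belong to two families. The first assumes a Gaussian design. Here the dependence on $k$ fell from exponential (Li and Liang, 2018) to subexponential (Chen, Li and Song, 2020) and then to quasi-polynomial (Diakonikolas and Kane, 2020). Diakonikolas and Kane (2025) estimate the density in polynomial time when the noise is as large as the coefficients, and ask whether the parameters can be estimated in polynomial time. Related models have recently been solved in polynomial time (Diakonikolas et al., 2026; Zhou, 2026).

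The second family allows other designs, at a price. Algebraic methods and list-decodable regression take time exponential in $k$ (Vidal, Ma and Sastry, 2005; Karmalkar, Klivans and Kothari, 2019; Raghavendra and Yau, 2020). Tensor methods need linearly independent coefficients (Chaganty and Liang, 2013), and sometimes also the score function of the design (Sedghi, Janzamin and Anandkumar, 2016).

This paper gives a polynomial-time algorithm for a nonparametric class of unknown designs, with no independence condition on the coefficients. The class contains every centered sub-Gaussian design perturbed by Gaussian noise of comparable scale, as in smoothed analysis (Spielman and Teng, 2004). To our knowledge, no algorithm subexponential in $k$ was known for this class.

Our starting point is the treatment of ecological inference by McCartan and Kuriwaki (2025). They observe that when random coefficients are unrelated to the predictors, the regression function lies in a restricted linear class. A positivity condition makes evaluation at unobserved points continuous on that class, and debiasing makes first-stage errors enter only through products. None of this requires a model for the design.

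Two obstacles arise in our problem. First, their positivity condition compares the design directly with the points of interest. In high dimension, we must evaluate the regression function where the design has exponentially little mass. Section 2 resolves this with a coupling argument.

Second, our restricted class depends on the unknown coefficients. Section 3 learns it one frequency scale at a time, and debiases at each scale so that errors do not accumulate. Section 4 treats density estimation and the role of positivity. All proofs are in the Appendix.

## 2 Identification

### 2.1 Mixture model and estimand

We observe i.i.d. copies of $(X,Y)\in\mathbb R^d\times\mathbb R$, where
$$Y=B^\top X+\xi,\qquad \mathbb P(B=\beta_j)=w_j,\quad j=1,\dots,k.$$
The laws of $X$ and $\xi$ are unknown. Write $\varphi(\omega)=\mathbb E e^{\mathrm i\omega\xi}$, and fix a frequency $\Omega\ge1$.

**Assumption CAR** (Coarsening at random). *$B$, $X$ and $\xi$ are independent.*

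**Assumption BND** (Bounds). *For all $j$, $\|\beta_j\|\le1$ and $w_j\ge w>0$. For $0\le\omega\le\Omega$, $|\varphi(\omega)|\ge\vartheta>0$.*

The bound on $\beta_j$ only fixes the units of $Y$. Our estimand is the characteristic function of $B$,
$$f(x)=\sum_j w_je^{\mathrm i\beta_j^\top x}.$$
As is standard in random coefficient models (Beran and Hall, 1992), Assumption CAR gives
$$\mathbb E[e^{\mathrm i\omega Y}\mid X]=\varphi(\omega)f(\omega X).\tag{1}$$

### 2.2 Identification away from the design

Throughout, $G,G_1,G_2,\dots$ denote $N(0,I_d)$ vectors. Call a random vector **$q$-tame** if it has the law of $\lambda_1G_1+\dots+\lambda_qG_q$, where the $|\lambda_i|\le1$ are constants and the $G_i$ may be *arbitrarily dependent*.

**Assumption SG** (Sub-Gaussian design). *$X$ is $q$-tame.*

**Assumption POS** (Positivity). *There are a $q$-tame $U$ and a $\delta\in(0,1]$ such that $\mathbb P(X\in A)\ge\delta\,\mathbb P(U+G/q\in A)$ for all Borel sets $A$, where $G$ is independent of $U$.*

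Tameness is a form of sub-Gaussianity. Hua, Song and Tudose (2026) prove that every $V$ satisfying $\mathbb Ee^{a^\top V}\le e^{\|a\|^2/2}$ for all $a$ is a sum of a universal number of standard Gaussian vectors. For centered Lipschitz images of a Gaussian, which include strongly log-concave laws, tameness already follows from the Clark–Ocone formula (see Eldan and Mikulincer, 2020). We use these results only to interpret the assumptions.

In particular, both assumptions hold for $X=X_0+\sigma G$ with $X_0$ any centered sub-Gaussian vector independent of $G$. Then $q$ depends only on $\sigma$ and the sub-Gaussian constant. We treat $q$ as a constant and set
$$m=64q^2(2q+1)^2,\qquad \sigma_0=1/(q\sqrt m).$$

The vector $G/q$ is a sum of $m$ independent pieces $\sigma_0G_i$. If the pieces are made dependent, they can cancel $U$ and replace it by something else.

**Lemma 2.1.** *Let $V=\sum_{i\le q+1}\lambda_iG_i$ with $|\lambda_i|\le8$. There is a coupling of $U$ with standard Gaussians $G'_1,\dots,G'_m$ under which $U+\sigma_0\sum_iG_i'$ has the law of $V$.*

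A multilinear form is not very sensitive to how its arguments are coupled.

**Lemma 2.2.** *Let $v_0,\dots,v_m$ be independent square-integrable random vectors in $\mathbb C^M$, and let $T$ be a multilinear form. There are functions $\kappa_i:\mathbb C^M\to[0,\infty]$ with $\mathbb E\kappa_i(v_i)\le M$ such that, whenever all $\kappa_i(u_i)$ are finite,*
$$|T(u_0,\dots,u_m)|^2\le \mathbb E|T(v_0,\dots,v_m)|^2\prod_i\kappa_i(u_i).$$

**Theorem 2.1** (Extrapolation). *Let $h(x)=\sum_{l\le M}c_le^{\mathrm i\gamma_l^\top x}$, with arbitrary $c_l\in\mathbb C$ and $\gamma_l\in\mathbb R^d$. Under Assumption POS, for every $q$-tame $V$ and $t>0$,*
$$\mathbb P\Big(|h(V)|^2>\delta^{-1}(M/t)^{m+1}\,\mathbb E|h(X)|^2\Big)\le(m+1)t.$$

The bound involves neither the dimension nor the frequencies. Applied to the difference of two candidates for $f$, it shows that (1) identifies $f$ in a quantitative sense, even at points far from the design.

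## 3 Estimation

The algorithm is given $k,q,w,\delta,\vartheta,\Omega$ and an accuracy $\varepsilon\in(0,1)$. We work with real arithmetic, and count least squares and eigendecomposition as polynomial-time operations. Put
$$N=\frac{2dk\Omega}{w\delta\vartheta\varepsilon},\qquad p=22(m+1)+32,\qquad \eta=N^{-C}.$$

We write $A\lesssim A'$ if $A\le(N\log(1/\eta))^{C'}A'$, where $C'$ depends only on $q$. The constant $C$ is chosen last, so large that every factor hidden in this notation is at most $\eta^{-1/8}$. All polynomial degrees below depend only on $q$.

The estimator visits scales $s$ that double from about $\eta$ up to $\Omega$, in the manner of frequency marching (Barnett et al., 2017). At each scale it fits (1) in a small linear class, then uses the fit to build the class for the next scale. Enlarging and recompressing a class is also the pattern in Li and Liu (2022), who work with Hermite-type moment tensors.

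### 3.1 A sieve learned from the data

A **sieve** is a list of formal variables together with a list of *relations*, which are polynomials of degree at most 3. The variables include $b=(b_1,\dots,b_d)$. Each component $j$ assigns values to the variables so that:

- $b=\beta_j$;
- every variable has modulus at most 1;
- every relation vanishes.

These values are unknown to the algorithm. We write $P[j]$ for the resulting value of a polynomial $P$, and set $L_0(P)=\sum_jw_jP[j]$.

Let $\mathcal P_D$ be the space of complex polynomials of degree at most $D$. Let $\mathcal I_D$ be the span of the relations multiplied by monomials of degree at most $D-3$. Define $\|P\|_D$ as the Euclidean distance, in coefficients, from $P$ to $\mathcal I_D$. Our sieves have $\lesssim1$ variables, so
$$\|P\|_{D+1}\le\|P\|_D,\qquad \|PQ\|_{D+D'}\lesssim\|P\|_D\|Q\|_{D'},\qquad |P[j]|\lesssim\|P\|_D.\tag{2}$$

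The *trivial sieve* has only the variables $b$ and no relations. A *landmark sieve* is specified by points $z_1,\dots,z_k\in\mathbb R^d$ and a positive definite matrix $\Gamma$. It has further variables $c_1,\dots,c_k$, with $c_l[j]=e^{\mathrm i\beta_j^\top z_l}$.

Let $\mu$ be the vector of monomials of degree at most 1 in $b$ and at most 2 in $c$, and let $\Sigma=\sum_jw_j\,\mu[j]\mu[j]^*$. The landmark sieve also has a vector $r$ of variables, and its relations are the entries of $\mu-w^{-1/2}\Gamma^{1/2}r$.

We call the trivial sieve **$s$-accurate** if $s\le\eta$. We call a landmark sieve **$s$-accurate** if the following two conditions hold.

- **(S1)** With probability at least $1-\eta^{1/2}$, a point $x\sim N(0,s^2I)$ admits a linear form $E_x$ in $c$, with coefficients of modulus at most $2k$, such that $|E_x[j]-e^{\mathrm i\beta_j^\top x}|\le\eta^2$ for all $j$.
- **(S2)** $\Sigma+\eta^4I\preceq\Gamma\preceq\Sigma+3\eta^4I$.

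Under (S2), $r[j]=w^{1/2}\Gamma^{-1/2}\mu[j]$ has norm at most 1, as a sieve requires. Moreover, for every coefficient vector $\alpha$,
$$\|\alpha^*\mu\|_3\le w^{-1/2}(\alpha^*\Gamma\alpha)^{1/2}\le w^{-1/2}\Big(\max_j|\alpha^*\mu[j]|+2\eta^2\|\alpha\|\Big).\tag{3}$$
So a combination of these monomials that is small on every component is also small in a seminorm that we can compute.

### 3.2 Debiased features

We want a feature $\psi(x)\in\mathcal P_D$ with $\psi(x)[j]\approx e^{\mathrm i\beta_j^\top x}$. Then $f(x)\approx L_0(\psi(x))$ is linear in the unknown $L_0$. We obtain it from the differential equation of the exponential.

Put $\ell_x=\mathrm i\,b^\top x$. An **$(A,e)$-path of order $D$ for $x$** is an absolutely continuous map $\Phi:[0,1]\to\mathcal P_{D-1}$ with $\Phi(0)=1$, whose residual $\rho=\Phi'-\ell_x\Phi$ is square integrable, and such that
$$\sup_u\|\Phi(u)\|_D\le A,\qquad \int_0^1\|\rho(u)\|_D^2\,du\le e^2.$$
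We call $A$ the size and $e$ the error.

**Lemma 3.1.** *Let $\Phi$ be an $(A,e)$-path of order $D$ for $x$, and $\Psi$ an $(A',e')$-path of order $D'$ for $x'$.*

1. *$|\Phi(1)[j]-e^{\mathrm i\beta_j^\top x}|\lesssim e$ for all $j$.*
2. *$\Phi\Psi$ is a path of order $D+D'$ for $x+x'$, with size $\lesssim AA'$ and error $\lesssim eA'+Ae'$.*
3. *If $x=x'$, then $\|\Phi(1)-\Psi(1)\|_{D+D'}\lesssim eA'+Ae'$.*
4. *If $e\le1$, then $x$ has a path of order $pD$ with size $\lesssim A$ and error $\lesssim e^p$.*

Part 4 is the debiasing step. The corrected path has a residual that is a product of $p$ first-stage residuals, as in double robustness (Chernozhukov, Newey and Singh, 2022) and its higher-order versions (Robins et al., 2008).

To compute the feature, fix a sufficiently large $D=D(q)$. Consider paths in $\mathcal P_{D-1}$ that start at 1 and are linear on each of $\lceil\eta^{-2p}\rceil$ equal intervals. Among them, take the minimum-norm minimizer of
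$$\int_0^1\|\Phi\|_D^2+\eta^{-2p}\int_0^1\|\Phi'-\ell_x\Phi\|_D^2.\tag{4}$$
This is a least-squares problem. Call $x$ **regular** if the minimizer is an $(\eta^{-1},\eta^{p-1})$-path of order $D+1$. Set $\psi(x)=\Phi(1)$ if $x$ is regular, and $\psi(x)=0$ otherwise.

A random vector is **admissible at scale $s$** if it has the law of $t+\sum_{i\le q+1}\lambda_iG_i$, with constants $|\lambda_i|\le8s$ and $\|t\|\le2\eta^5$. The $G_i$ may again be dependent.

**Proposition 3.1.** *If the sieve is $s$-accurate and $s\le\Omega$, then every vector admissible at scale $s$ is regular, except with probability $\lesssim\eta^p$.*

### 3.3 Estimation of $f$ and renewal of the sieve

Let $D_*=(m+2)(D+1)$. Draw $n=\lceil\eta^{-3p}\rceil$ fresh observations. Over linear functionals $L$ on the Euclidean space $\mathcal P_{D_*}/\mathcal I_{D_*}$, compute the ridge estimator
$$\hat L=\arg\min_L\ \frac1n\sum_{i=1}^n\big|e^{\mathrm isY_i}-L(\psi(sX_i))\big|^2+\eta^{p-2}\|L\|^2,\qquad \hat f(x)=\frac{\hat L(\psi(x))}{\hat L(\psi(0))}.$$
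The denominator removes the unknown factor $\varphi(s)$. The features have degree at most $D$, but $L$ must be bounded up to degree $D_*$. This constraint lets the argument of Theorem 2.1 apply to $\hat f-f$, which is not an exponential sum.

**Proposition 3.2.** *Suppose that Assumptions CAR, BND, SG and POS hold, and that the sieve is $s$-accurate with $\eta/2<s\le\Omega$. Except with probability $\lesssim\eta$ over the sample, every $V$ admissible at scale $s$ satisfies*
$$\mathbb P_V\big(|\hat f(V)-f(V)|>\eta^{15}\big)\lesssim\eta^{10}.\tag{5}$$

We renew the sieve in three steps.

1. Draw $K=\lceil1/\eta\rceil$ independent points $\tilde z_i\sim N(0,4s^2I)$. Let the columns of $W$ be the top $k$ orthonormal eigenvectors of the Hermitian part of the matrix $(\hat f(\tilde z_i-\tilde z_l)/K)_{il}$.
2. Select $k$ rows of $W$ such that every row is a combination of them with coefficients of modulus at most 2. The corresponding points are the new landmarks.
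3. Form a Hermitian estimate $\hat\Sigma$ from finite differences of $\hat f$ with step $\eta^5$, and set $\Gamma=\hat\Sigma+2\eta^4I$.

**Proposition 3.3.** *If (5) holds for every vector admissible at scale $s$, these steps return a $2s$-accurate sieve, except with probability $\lesssim\eta^{1/2}$.*

### 3.4 Properties of the proposed estimator

Start from the trivial sieve at a scale $s=2^{-J}\Omega\in(\eta/2,\eta]$. Alternate regression and renewal, and return the fit at $s=\Omega$.

**Theorem 3.1.** *Under Assumptions CAR, BND, SG and POS, the estimator uses $N^{O_q(1)}$ observations and operations, and $\hat f$ can be evaluated in $N^{O_q(1)}$ operations. With probability at least $1-\varepsilon$, for every $q$-tame $V$ and every $|\omega|\le\Omega$,*
$$\mathbb P_V\big(|\hat f(\omega V)-f(\omega V)|>\varepsilon\big)\le\varepsilon.$$

No separation is needed here, and $V$ need not follow the design. When the coefficients are separated, they can be read off from $\hat f$.

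**Theorem 3.2.** *Suppose also that $\|\beta_j-\beta_l\|\ge\Delta$ for $j\ne l$, and that $\Omega\ge\Delta^{-1}\sqrt{2\log(4k)}$. With $N^{O_q(1)}$ observations and operations, one can compute estimates such that, with probability at least $1-\varepsilon$ and after relabeling,*
$$\|\hat\beta_j-\beta_j\|\le\varepsilon\quad\text{and}\quad|\hat w_j-w_j|\le\varepsilon\qquad\text{for all }j.$$

Take $\Omega=\Delta^{-1}\sqrt{2\log(4k)}$, and consider three cases.

- **No noise.** Here $\vartheta=1$, so the time is $\mathrm{poly}(d,k,1/w,1/\delta,1/\Delta,1/\varepsilon)$.
- **Gaussian noise of variance at most $\tau^2$.** Here $\vartheta=(4k)^{-\tau^2/\Delta^2}$, so the time remains polynomial for $\tau=O(\Delta)$.
- **Arbitrary noise of variance $\tau^2$.** Since $|\varphi(\omega)|\ge1-\omega^2\tau^2/2$, the time remains polynomial when $\Delta\ge\tau\sqrt{2\log(4k)}$.

## 4 Further Extensions

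### 4.1 Conditional densities

Without separation, the coefficients may not be estimable from polynomially many observations. The conditional density $\pi(y\mid x)$ of $Y$ still is.

**Corollary 4.1.** *Suppose that Assumptions CAR, SG and POS hold, that $\|\beta_j\|\le1$ and $w_j\ge w$, and that $\xi\sim N(0,\tau^2)$ with $\tau\in(0,1]$ known. In time $\mathrm{poly}(d,k,1/w,1/\delta,1/\tau,1/\varepsilon)$, one can compute $\hat\pi$ such that, with probability at least $1-\varepsilon$, every $q$-tame $V$ satisfies*
$$\mathbb P_V\Big(\int|\hat\pi(y\mid V)-\pi(y\mid V)|\,dy>\varepsilon\Big)\le\varepsilon.$$

### 4.2 Sensitivity to positivity

Sub-Gaussianity alone is unlikely to suffice. The following reduction adapts the parity construction used for mixtures of subcubes (Chen and Moitra, 2019).

**Proposition 4.1.** *Suppose that the conclusion of Theorem 3.2 held for $\xi=0$ and $X$ uniform on $\{-1,1\}^d$. Then parities of $r$ out of $d$ bits could be learned at noise rate $1/4$ in time $\mathrm{poly}(d,2^r)$.*

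For $r$ small relative to $d$, the best known algorithms for that problem take time $d^{\Omega(r)}$ (see Valiant, 2015). By contrast, Theorem 3.2 applies once the same design is perturbed by a Gaussian of any fixed variance.

## 5 Conclusion

Mixtures of linear regressions can be learned in polynomial time without knowing the design. Regression within a restricted class takes the place of Gaussian moment identities, positivity permits extrapolation, and debiasing keeps the iteration stable.

The result has three limitations. The exponent is very large and grows with $q$, so we make no claim of practicality. We need a lower bound on the weights, even for density estimation. Assumption POS also excludes some continuous designs, such as the uniform law on a cube. Whether polynomial time is possible for every log-concave design remains open.

## Appendix: Proofs

### A.1 Proof of Lemma 2.1

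Take $U$ independent of $V$. Then $V-U$ is a sum of $2q+1$ vectors $Z$, each distributed as $N(0,\lambda^2I)$ for some $|\lambda|\le8$. Let $n_0=32q^2(2q+1)$, so that $m=2n_0(2q+1)$ and $n_0\sigma_0=4$.

For each $Z$, take an independent $G$ and put
$$G_\pm=Z/8\pm(1-\lambda^2/64)^{1/2}G.$$
Both vectors are standard Gaussian, and $Z=n_0\sigma_0(G_++G_-)$. Listing each $G_\pm$ a total of $n_0$ times gives the required $m$ vectors. ∎

### A.2 Proof of Lemma 2.2 and Theorem 2.1

Let $S_i=\mathbb Ev_iv_i^*$. Put $\kappa_i(u)=u^*S_i^+u$ on the range of $S_i$, and $\kappa_i(u)=\infty$ elsewhere. Then $\mathbb E\kappa_i(v_i)=\operatorname{rank}S_i\le M$.

By independence, $\mathbb E|T(v_0,\dots,v_m)|^2$ is the squared Frobenius norm of the form $T(S_0^{1/2}\,\cdot\,,\dots,S_m^{1/2}\,\cdot\,)$. The Cauchy–Schwarz inequality gives the lemma.

For the theorem, let $v(x)=(e^{\mathrm i\gamma_l^\top x})_l$ and $T(u_0,\dots,u_m)=\sum_lc_l\prod_iu_{il}$. Then
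$$T(v(x_0),\dots,v(x_m))=h\Big(\sum_ix_i\Big).$$
Take $x_0=U$ and $x_i=\sigma_0G_i$ for $i\ge1$, all independent. Assumption POS gives $\mathbb E|T|^2\le\delta^{-1}\mathbb E|h(X)|^2$.

The coupling of Lemma 2.1 has the same marginals. Under it, each $\kappa_i$ therefore exceeds $M/t$ with probability at most $t$. A union bound finishes the proof. ∎

### A.3 Proof of Lemma 3.1

Let $\rho$ and $\rho_\Psi$ be the two residuals. We use (2) throughout.

*Part 1.* The derivative of $\Phi(u)[j]\,e^{\mathrm i(1-u)\beta_j^\top x}$ has modulus $|\rho(u)[j]|$. Integrate over $[0,1]$.

*Part 2.* Since $\ell_{x+x'}=\ell_x+\ell_{x'}$, the residual of $\Phi\Psi$ is $\rho\Psi+\Phi\rho_\Psi$.

*Part 3.* The derivative of $\Phi(u)\Psi(1-u)$ is $\rho(u)\Psi(1-u)-\Phi(u)\rho_\Psi(1-u)$. Its integral is $\Phi(1)-\Psi(1)$.

*Part 4.* Write $(F*H)(u)=\int_0^uF(u-v)H(v)\,dv$. Because $\Phi(0)=1$,
$$(\partial_u-\ell_x)(\Phi*H)=H+\rho*H.$$
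The path
$$\Phi+\sum_{i=1}^{p-1}(-1)^i\,\Phi*\rho^{*i}$$
starts at 1 and has degree at most $pD-1$. Its residual telescopes to $(-1)^{p-1}\rho^{*p}$. Young's inequality gives the stated size and error. ∎

### A.4 Proof of Proposition 3.1

By Gaussian concentration, each Gaussian vector below has norm $\lesssim s$ except with probability $\eta^p$. We work on these events, so all points have norm $\lesssim1$.

*Step 1: a first path.* We claim that an admissible vector has a path of constant order, size $\lesssim1$ and error $\lesssim\eta$, except with probability $\lesssim\eta^p$.

The constant path $\Phi=1$ has error at most $\|x\|$. This proves the claim for the trivial sieve, and it handles the shift $t$ in any sieve.

For a landmark sieve, put $\varrho_0=(4p+3)^{-1/2}$. Each $\lambda_iG_i$ is a sum of $\lceil4/\varrho_0\rceil$ equal vectors of the form $\lambda G$ with $0\le\lambda\le2s\varrho_0$. By Lemma 3.1(2), it suffices to treat $x=\lambda G$.

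We use a random self-reduction in the style of Blum, Luby and Rubinfeld (1993). Let $\mathcal S$ be the set of points that admit the form in (S1). For $0\le\varrho\le\varrho_0$, put
$$H_\varrho(g)=\mathbb P_{G'}\big(s(\varrho g+\sqrt{1-\varrho^2}\,G')\notin\mathcal S\big).$$
Nelson's (1973) inequality says that the Gaussian noise operator with correlation $\varrho$ is a contraction from $L^2$ to $L^{a}$ whenever $\varrho^2\le1/(a-1)$. With $a=4p+4$, it gives $\|H_\varrho\|_{a}\le\eta^{1/4}$. Hence
$$\mathbb P(H_\varrho(G)\ge1/2)\le(2\eta^{1/4})^{4p+4}\lesssim\eta^{p+1}.$$

If $H_\varrho(g)<1/2$, the symmetry of $G'$ provides a $g'$ for which both points $s(\varrho g\pm\sqrt{1-\varrho^2}\,g')$ lie in $\mathcal S$. Multiplying their linear forms gives a quadratic polynomial in $c$. Its coefficients are $\lesssim1$, and on every component it is within $3\eta^2$ of $e^{\mathrm i\beta_j^\top(2s\varrho g)}$.

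Apply this with $2s\varrho=\lambda i/K$ for $i=1,\dots,K$, where $K=\lceil1/\eta\rceil$. Except with probability $\lesssim\eta^p$, we obtain quadratics $Q_i$ with
$$|Q_i[j]-e^{\mathrm i(i/K)\beta_j^\top x}|\le3\eta^2\qquad\text{for all }i,j.$$
Put $Q_0=1$, and let $\Phi$ interpolate linearly between the values $\Phi(i/K)=Q_i$. Its size is $\lesssim1$.

At each time, the residual of $\Phi$ is a combination of the entries of $\mu$ with coefficient norm $\lesssim K$. By Taylor's formula, on each component it is
$$\lesssim K\eta^2+\|x\|^2/K+\|x\|\eta^2\lesssim\eta.$$
By (3), its seminorm is $\lesssim\eta$. This proves the claim.

*Step 2: debiasing.* Lemma 3.1(4) now gives a path $\Phi$ of some constant order $D_1$, with size $\lesssim1$ and error $\lesssim\eta^p$. We take $D=D_1+2$.

*Step 3: the computed path.* Let $\bar\Phi$ be the linear interpolant of $\Phi$ on the grid used in (4). On each cell, its residual equals
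$$\operatorname{avg}(\rho)+\ell_x\big(\operatorname{avg}(\Phi)-\bar\Phi\big),$$
where averages are over that cell. The first term has $L^2$ norm $\lesssim\eta^p$. Since $\Phi'=\ell_x\Phi+\rho$, the integral of $\|\Phi'\|_{D_1+1}$ over a cell is $\lesssim\eta^{2p}$. So the second term is $\lesssim\eta^{2p}$.

The minimum of (4) is therefore $\lesssim1$, and the minimizer $\tilde\Phi$ has error $\lesssim\eta^p$. Finally,
$$\sup_u\|\tilde\Phi(u)\|_{D+1}\le1+\int_0^1\|\tilde\Phi'\|_{D+1}\lesssim1.$$
By the choice of $C$, the point is regular. ∎

### A.5 Proof of Proposition 3.2

*Step 1: error on the design.* Let $v$ be the class of $\psi(sX)$ in $\mathcal P_{D_*}/\mathcal I_{D_*}$, written in an orthonormal basis. Then $\|v\|\le\eta^{-1}$. Let $\theta_0$ and $\hat\theta$ be the vectors that represent $\varphi(s)L_0$ and $\hat L$. By (2), $\|\theta_0\|\lesssim1$. Put
$$\lambda=\eta^{p-2},\qquad S=\mathbb E\,\bar vv^\top,\qquad \zeta=\mathbb E\,\bar ve^{\mathrm isY}.$$

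At regular points, Lemma 3.1(1) gives
$$|L_0(\psi(x))-f(x)|\lesssim\eta^{p-1}.\tag{6}$$
At other points, $v=0$. So (1) implies $\|\zeta-S\theta_0\|\lesssim\lambda$.

By Chebyshev's inequality, the sample versions $\hat S$ and $\hat\zeta$ are within $\lambda$ of $S$ and $\zeta$, except with probability $\lesssim\eta$. On this event,
$$(\hat S+\lambda I)(\hat\theta-\theta_0)=\hat\zeta-\hat S\theta_0-\lambda\theta_0$$
has norm $\lesssim\lambda$. Therefore $\Lambda=\hat L-\varphi(s)L_0$ satisfies
$$\|\Lambda\|\lesssim1,\qquad \mathbb E|\Lambda(\psi(sX))|^2\lesssim\eta^{p-2}.\tag{7}$$

*Step 2: an approximate product form.* Define $T(P_0,\dots,P_m)=\Lambda(P_0\cdots P_m)$. This is a multilinear form on $\mathcal P_{D+1}/\mathcal I_{D+1}$, a space of dimension $M\lesssim1$. Write $T(\mathbf x)$ for its value at $(\psi(x_0),\dots,\psi(x_m))$. We always have $|T(\mathbf x)|\lesssim\eta^{-m-1}$.

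Suppose that $x_0,\dots,x_m$ and their sum are all regular. Parts 2 and 3 of Lemma 3.1 then give
$$\Big|T(\mathbf x)-\Lambda\Big(\psi\Big(\sum_ix_i\Big)\Big)\Big|\lesssim\eta^{p-m-2}.\tag{8}$$

Take $x_0=sU$ and $x_i=s\sigma_0G_i$ for $i\ge1$, all independent. These vectors and their sum are admissible, and the law of the sum is at most $\delta^{-1}$ times the law of $sX$. By (7), (8) and Proposition 3.1,
$$\mathbb E|T(\mathbf x)|^2\lesssim\eta^{p-2}+\eta^{2p-2m-4}+\eta^{p}\eta^{-2m-2}\lesssim\eta^{p-2m-2}.$$

*Step 3: extrapolation.* Let $V$ be admissible with shift $t$. By Lemma 2.1, scaled by $s$, the same marginals can be coupled so that they sum to $V-t$. Add $t$ to $x_1$. The resulting vectors $x_i'$ are admissible and sum to $V$.

Take the functions $\kappa_i$ from Lemma 2.2, applied to the independent vectors $\psi(x_i)$. For $i\neq1$,
$$\mathbb P\big(\kappa_i(\psi(x'_i))>M\eta^{-20}\big)\le\eta^{20}.$$
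Since $\|t\|\le s\sigma_0$, the likelihood ratio of $x_1'$ to $x_1$ has second moment at most $e$. By Cauchy–Schwarz, the corresponding probability for $i=1$ is at most $\sqrt e\,\eta^{10}$.

So, except with probability $\lesssim\eta^{10}$, all the $x_i'$ and $V$ are regular, and
$$|T(\mathbf x')|\lesssim\eta^{p/2-m-1}\,\eta^{-10(m+1)}=\eta^{16}.$$
On this event, (6) and (8) give
$$|\hat L(\psi(V))-\varphi(s)f(V)|\lesssim\eta^{16}.$$

The constant vector $0$ is admissible, so this bound holds at $0$, where $f(0)=1$. Dividing, and using $|\varphi(s)|\ge\vartheta$, gives (5). ∎

### A.6 Proof of Proposition 3.3

Every point at which $\hat f$ is evaluated is a signed sum of at most four candidates $\tilde z_i$, plus a sum of at most two coordinate vectors of length $\eta^5$. For fixed indices, such a point is admissible at scale $s$. There are $\lesssim K^4$ choices. By (5), all these values are accurate to $\eta^{15}$, except with probability $\lesssim\eta^6$.

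*Condition (S1).* Let $A_{ij}=(w_j/K)^{1/2}e^{\mathrm i\beta_j^\top\tilde z_i}$. The matrix in step 1 is within $\eta^{15}$ of $AA^*$ in operator norm, and $AA^*$ has rank at most $k$. Weyl's inequality gives
$$\|(I-WW^*)A\|^2\le2\eta^{15}.$$

The rows in step 2 form a barycentric spanner (Awerbuch and Kleinberg, 2008), which we find as follows. Greedy pivoting gives $k$ rows whose determinant has modulus at least $K^{-k/2}$. While some row needs a coefficient of modulus above 2, swap it in. Each swap at least doubles the modulus of the determinant, which never exceeds 1. So $O(k\log K)$ swaps suffice.

Let $u(x)=(e^{\mathrm i\beta_j^\top x})_{j\le k}$. A linear relation among rows of $W$ also holds among the rows of $WW^*A$. Hence every $u(\tilde z_i)$ is a combination of the landmark vectors $u(z_l)$ with coefficients of modulus at most 2, up to an entrywise error of
$$(1+2k)(2K\eta^{15}/w)^{1/2}\lesssim\eta^7.$$

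Now add an independent $x\sim N(0,4s^2I)$ to the candidates. Among the $K+1$ vectors $u(\cdot)$, choose a basis of their span with maximal volume, breaking ties at random. By Cramer's rule, every vector is a combination of this basis with coefficients of modulus at most 1. By exchangeability, $u(x)$ belongs to the basis with probability at most $k/(K+1)$.

Whenever $u(x)$ is outside the basis, composing the two representations gives the form required in (S1). By Markov's inequality, the conditional probability that $x$ has no such representation exceeds $\eta^{1/2}$ with probability at most $k\eta^{1/2}$.

*Condition (S2).* Each entry of $\Sigma$ is $\sum_jw_je^{\mathrm i\beta_j^\top z}$ with at most two coordinates of $\beta_j$ inserted as factors. Here $z$ is a signed sum of at most four landmarks.

Replace each coordinate $\beta_{ja}$ by $(e^{\mathrm i\eta^5\beta_{ja}}-1)/(\mathrm i\eta^5)$. This changes the entry by at most $2\eta^5$. It also turns the entry into a combination of at most four values of $f$, with coefficients of modulus at most $\eta^{-10}$.

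Substituting $\hat f$ and taking the Hermitian part defines $\hat\Sigma$. Then $\|\hat\Sigma-\Sigma\|\lesssim\eta^5$, so $\|\hat\Sigma-\Sigma\|\le\eta^4$. This gives (S2). ∎

### A.7 Proof of Theorem 3.1

The trivial sieve is accurate at the first scale. Propositions 3.2 and 3.3 carry accuracy from each scale to the next. Conditions (S1) and (S2) contain no hidden factors, so nothing accumulates across scales.

There are $\lesssim1$ scales, so the total failure probability is $\lesssim\eta^{1/2}$, which is below $\varepsilon$. At the last scale, (5) holds with $s=\Omega$, and $\omega V$ is admissible. Every step has size $\eta^{-O(p)}=N^{O_q(1)}$. ∎

### A.8 Proof of Theorem 3.2

We use a matrix pencil at random Gaussian frequencies, following Huang and Kakade (2015). Work on the event that (5) holds at $s=\Omega$, and note that $1/\Delta\lesssim1$.

Draw $K=\lceil1/\eta\rceil$ independent points $\tilde z_i\sim N(0,\Omega^2I)$. Put $Z_{ij}=K^{-1/2}e^{\mathrm i\beta_j^\top\tilde z_i}$ and $A=Z\operatorname{diag}(\sqrt{w_j})$.

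The matrix $Z^*Z$ has unit diagonal. Each off-diagonal entry has mean at most $e^{-\Omega^2\Delta^2/2}\le1/(4k)$ and variance at most $1/K$. Except with probability $\lesssim\eta$, Gershgorin's theorem gives $Z^*Z\succeq I/2$. Hence $A^*A\succeq(w/2)I$.

Define
$$F_0=AA^*,\qquad F_a=A\operatorname{diag}(\beta_{1a},\dots,\beta_{ka})A^*\quad(a=1,\dots,d).$$
Their entries are values and first derivatives of $f$ at $\tilde z_i-\tilde z_l$, up to known factors. As in A.6, $\hat f$ gives Hermitian estimates $\hat F_0$ and $\hat F_a$ with operator error $\lesssim\eta^5$.

Let $W$ hold the top $k$ eigenvectors of $\hat F_0$. Then $\|(I-WW^*)A\|^2\lesssim\eta^5$, and so $S=W^*F_0W\succeq(w/4)I$. The matrix $O=S^{-1/2}W^*A$ is unitary, and
$$M_a:=S^{-1/2}W^*F_aWS^{-1/2}=O\operatorname{diag}(\beta_{1a},\dots,\beta_{ka})O^*.$$
The plug-in versions $\hat S$ and $\hat M_a$ have error $\lesssim\eta^5$, because the inverse square root is Lipschitz with constant $\lesssim1$ on this range.

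Draw $g\sim N(0,I)$. The eigenvalues of $\sum_ag_aM_a$ are the numbers $\beta_j^\top g$. Except with probability $\lesssim\eta$, their gaps are at least $\eta\Delta$ and $\|g\|\lesssim1$. By the Davis–Kahan theorem, the unit eigenvectors $\hat o_j$ of $\sum_ag_a\hat M_a$ are within $\lesssim\eta^4$ of the columns $o_j$ of $O$, up to order and phase.

Finally, $o_j^*M_ao_j=\beta_{ja}$. Also $o_j^*So_j=(A^*WW^*A)_{jj}$, which is within $\lesssim\eta^5$ of $w_j$. So the estimates
$$\hat\beta_{ja}=\hat o_j^*\hat M_a\hat o_j,\qquad \hat w_j=\hat o_j^*\hat S\hat o_j$$
have error $\lesssim\eta^4$. The total failure probability is $\lesssim\eta^{1/2}$. ∎

### A.9 Proof of Corollary 4.1

Fourier inversion gives
$$\pi(y\mid x)=\frac1{2\pi}\int e^{-\mathrm i\omega y-\omega^2\tau^2/2}f(\omega x)\,d\omega.$$
Let $R=2q\sqrt{d/\varepsilon}$. Then $\mathbb P(\|V\|>R)\le\varepsilon$. For $\|x\|\le R$, the mass of $\pi(\cdot\mid x)$ outside $[-2R,2R]$ is at most $\varepsilon$.

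Choose $\vartheta=\varepsilon\tau/R$ and $\Omega=\tau^{-1}\sqrt{2\log(1/\vartheta)}$, so that Assumption BND holds. Truncating the integral to $[-\Omega,\Omega]$ costs $O(\varepsilon/R)$. For $|y|\le2R$ and $\|x\|\le R$, the integrand is $O(R)$-Lipschitz in $\omega$. A Riemann sum with $n_1=\lceil\Omega^2R^2/\varepsilon\rceil$ nodes therefore costs another $O(\varepsilon/R)$.

Apply Theorem 3.1 with accuracy $\varepsilon/n_1$. Let $\hat\pi$ be the real part of the Riemann sum with $\hat f$ in place of $f$, set to zero for $|y|>2R$. A union bound over the nodes gives $L^1$ error $O(\varepsilon)$, except with probability $2\varepsilon$ over $V$. Rescaling $\varepsilon$ completes the proof. ∎

### A.10 Proof of Proposition 4.1

A noisy parity example is a pair $(X,Z)$ with $Z=\nu\prod_{l\le r}X_{i_l}$. The sign $\nu$ is independent of $X$ and equals $-1$ with probability $1/4$.

Given $Z$, draw signs $\chi_1,\dots,\chi_r$ uniformly subject to $\prod_l\chi_l=Z$. Output $(X,Y)$ with $Y=r^{-1/2}\sum_l\chi_l$.

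Define $B_{i_l}=r^{-1/2}\chi_lX_{i_l}$, and set the other coordinates of $B$ to zero. Then $Y=B^\top X$. Given $(X,\nu)$, the signs of $B$ are uniform subject to having product $\nu$, so $B$ is independent of $X$.

The vector $B$ has norm 1 and takes $k=2^r$ values. Each has probability at least $2^{-r-1}$, and the separation is $2/\sqrt r$. An estimate of any one value to within $1/(3\sqrt r)$ reveals $\{i_1,\dots,i_r\}$. ∎
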